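# Transfer of weightless functions and a character formula at the compact elements of a $p$-adic group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a semisimple group over a $p$-adic field. A test function on $G$ is *weightless*, or strongly cuspidal, if all its proper constant terms vanish. By transferring functions from smaller groups, we prove that weighted orbital integrals separate the $G$-coinvariants of the space of weightless functions, as conjectured by Bezrukavnikov and Kazhdan. It follows that each representation of finite length has a canonical weightless pseudo-coefficient, which computes its character at all compact regular elements. We identify it with the Chern character in the Hochschild homology of any compactification of the category of representations to which the types extend.

## Introduction

Let $F$ be a finite extension of $\mathbb Q_p$, with $p$ arbitrary, and let $G$ be a connected semisimple $F$-group. Kazhdan's formula [Ka] expresses the value of a character at a regular elliptic element as an orbital integral of a pseudo-coefficient. Our aim is to construct a canonical refinement of the pseudo-coefficient that does the same at every regular compact element.

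Bezrukavnikov and Kazhdan [BeKa] predicted where this refinement should be found. At a non-elliptic element one must use Arthur's weighted orbital integral $WO_\gamma$. This is not conjugation invariant, but it becomes so on the space $\mathcal K$ of weightless functions. They conjectured that the $WO_\gamma$ identify the coinvariants $\mathcal K_G$ with a space of invariant distributions. They also conjectured that the part $\mathcal K^c_G$ carried by the compact elements is the image of compactly supported Hochschild homology in that of a compactified category of representations, and that the weighted orbital integrals of the Chern character of $\pi$ give the character $\Theta_\pi$. They treated the case of type $A_1$.

Our method resembles that of Broussous [Br], which rests on an idea of Henniart. He carries a known test function from a smaller group to $G$, through an isomorphism of Hecke algebras, and then reads off character values from its orbital integrals. Our transfer uses two facts.

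– Near a semisimple element whose centralizer lies in a Levi subgroup $L$, a function on $L$ can be transferred to $G$ with control of all its constant terms.

– An idempotent of the Bernstein centre does not see small translations by the centre of $L$. After applying it, the condition on the centralizer can be dropped.

We obtain the following results.

(i) The weighted orbital integrals embed $\mathcal K_G$ in the invariant distributions. The image is spanned by the restrictions of characters to bounded invariant open and closed sets (Theorem 7.3).

(ii) For each $\pi$ of finite length there is a unique $f_\pi\in\mathcal K^c_G$ such that $\Theta_\pi(\gamma)=WO_{\gamma^{-1}}(f_\pi)$ for all compact strongly regular $\gamma$. It lifts the class of the Euler–Poincaré function of $\pi$ (Theorem 8.1).

(iii) For any compactification, sending $f_\pi$ to the Chern character of $\pi$ defines a surjection from $\mathcal K^c_G$ onto the image of compactly supported Hochschild homology. It is an isomorphism if the representations compactly induced from compact open subgroups extend to perfect complexes (Theorem 9.2).

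Statements (i) and (ii) carry no hypothesis on $G$. The hypothesis in (iii) holds when the compactification has finite homological dimension, and any compactification satisfies it after an explicit modification at the boundary. We have not checked it for the particular compactification chosen in [BeKa]. For that one, unmodified, we claim only the surjection.

There is a second reason to be interested in (i). Local relative trace formulas, beginning with [Wa], produce invariant linear forms on strongly cuspidal functions. By (i), every such form on $\mathcal K$ depends only on the weighted orbital integrals.

Let us recall what was known. Arthur [Ar1] proved the formula in (ii) for cuspidal $\pi$, with $f_\pi$ a matrix coefficient. At elliptic elements, the formula for general $\pi$ is due to Schneider and Stuhler [SS], who generalized Kottwitz's function [Ko], and to Bezrukavnikov [Bez]. For $\mathrm{GL}(N)$ it was made explicit in [Br] and [BS]. Waldspurger [Wa] and Beuzart-Plessis [BP1] showed that the weighted orbital integrals of a weightless function form a quasi-character, and obtained surjectivity results. These concern the image of the map in (i). To our knowledge its kernel, on which the uniqueness of $f_\pi$ depends, had not been determined in higher rank.

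The plan is as follows. In §1 we place $\mathcal K$ at the head of a complex of constant terms, and in §2 we define the transfer. After a lemma on parabolic subgroups (§3), the transfer is used in §4 to show that a quotient of this complex is exact. We deduce in §5 that $\mathcal K_G$ embeds in the homology of the complex. In §6 we show that this homology is detected at regular elements. Statements (i), (ii) and (iii) are proved in §§7, 8 and 9. Two homological lemmas are postponed to Appendices A and B. We use freely the Bernstein centre [Be] and Harish-Chandra's descent [HC].

## 0. Notation

Algebraic groups are identified with their $F$-points. Until Proposition 5.2, $G$ may be any connected reductive group. Measures are normalized by a non-degenerate invariant form $B$ on $\mathfrak g$. We write:

– $A_0\subset P_0$ for a maximal split torus and a minimal parabolic subgroup;

– $W$, $\Delta$, $\rho$ for the Weyl group, the simple roots, and the half-sum of the positive roots with multiplicities;

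– $P_I=L_IU_I$ and $W_I$ for the standard parabolic subgroup of type $I\subset\Delta$ and its Weyl group;

– $A_L$ for the split centre of $L$, and $P(\lambda)$ for the parabolic subgroup defined by a cocharacter $\lambda$;

– $\mathcal H(X)$ for the locally constant compactly supported complex functions on $X$;

– $\mathfrak Z(G)$ for the Bernstein centre, and $i_P$ for normalized induction.

A group $S$ acts on $\mathcal H(S)$ by conjugation. We denote by $H_n(S,\cdot)$ the derived functors of coinvariants on smooth modules, and the hyperhomology of a complex. A module placed in cohomological degree $q$ contributes its $H_{n+q}$ to $H_n$.

For $S$ closed in $G$, let $\operatorname{ind}_S^G\tau=(\mathcal H(G)\otimes\tau)_S$, where this time $S$ acts by right and $G$ by left translations. This functor is exact, and Shapiro's lemma gives $H_*(G,\operatorname{ind}_S^G\tau)=H_*(S,\tau)$. For a parabolic subgroup $P$ we have $\operatorname{ind}_P^G\tau=i_P(\tau\otimes\delta_P^{1/2})$. Coinvariants under a unipotent group are exact.

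A *domain* is an open and closed, conjugation invariant subset that contains an element exactly when it contains its semisimple part. It is *bounded* if it meets each maximal torus in a compact set.

## 1. The complex of constant terms

For a parabolic subgroup $P=LU$ and $f\in\mathcal H(G)$, put
$$f^{(P)}(l)=\delta_P(l)^{1/2}\int_U f(lu)\,du .$$
The function $f$ is *weightless* if $f^{(P)}=0$ for every $P\neq G$, standard or not. These functions form a $G$-module $\mathcal K$.

Put $\mathcal C_I=\operatorname{ind}_{P_I}^G\mathcal H(L_I)$. This is the space of smooth sections of a bundle over the variety $\mathcal P_I$ of parabolic subgroups of type $I$. The fibre at $P=LU$ is $\mathcal H(P/U)$, twisted by the line of measures on $\mathfrak g/\mathfrak p=\mathfrak u^*$, and $f^{(P)}$ is canonically an element of it.

For $I'\subset I$, taking constant terms in each fibre defines a $G$-map $d_{I,I'}:\mathcal C_I\to\mathcal C_{I'}$. These maps are transitive. Placing $\mathcal C_I$ in degree $|\Delta\setminus I|$ and inserting the simplicial signs, we get a complex
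$$\mathcal C:\qquad \mathcal H(G)\longrightarrow\bigoplus_{|\Delta\setminus I|=1}\mathcal C_I\longrightarrow\cdots\longrightarrow\mathcal C_\emptyset,\qquad H^0(\mathcal C)=\mathcal K .$$

Two families of operators act on $\mathcal C$, fibre by fibre, and commute with $G$.

(a) For $z\in\mathfrak Z(G)$ with image $z_L\in\mathfrak Z(L)$, we have $(zf)^{(P)}=z_Lf^{(P)}$. Indeed, for $\sigma$ irreducible, $\sigma(f^{(P)})$ is the value at $(1,1)$ of the kernel of $i_P(\sigma)(f)$.

(b) A domain $\Omega$ acts through multiplication by $1_\Omega$, since $lu$ and $l$ have conjugate semisimple parts.

By (b), $H_0(G,\mathcal C)$ has a *stalk* at each semisimple $s$, namely the direct limit of $1_\Omega H_0(G,\mathcal C)$ over the domains $\Omega\ni s$. Thus each class has a support. Every class is carried by a bounded domain. So, by compactness, a class is killed by any domain that misses its support.

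## 2. Transfer from a subgroup

Let $s\in G$ be semisimple. Let $H$ be either $Z_G(s)$, which may be disconnected, or a Levi subgroup containing $Z_G(s)$. There are arbitrarily small domains $\omega\ni s$ in $H$ with the following properties. The function $D^G_H(x)=\det(1-\operatorname{Ad}x\mid\mathfrak g/\mathfrak h)$ does not vanish on $\omega$, and conjugation identifies $G\times_H\omega$ with a domain $\Omega$ of $G$ (see [Wa], §3). We call such an $\omega$ *small*.

Let $\mathcal P_I^H$ be the set of $Q\in\mathcal P_I$ of the form $P(\lambda)$, with $\lambda$ a cocharacter of $H$. It is a finite union of compact $H$-orbits. We write $Q=L_QU_Q$ with $L_Q=Z_G(\lambda)$. Any parabolic subgroup meeting $\omega$ is of this form, because the semisimple elements of $\omega$ have their centralizers in $H$. Put
$$\mathcal C^H_I=\bigoplus_{Q\in\mathcal P^H_I/H}\operatorname{ind}_{H\cap Q}^H\mathcal H(\omega\cap L_Q).$$
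Its elements are sections over $\mathcal P_I^H$. The constant terms in $H$ make these spaces into a complex $\mathcal C^H$, which begins with $\mathcal H(\omega)$.

**Proposition 2.1.** *There is a $G$-morphism of complexes $t:\operatorname{ind}_H^G\mathcal C^H\to1_\Omega\mathcal C$, compatible with multiplication by domains, with the following properties.*

*(i) The section $t(h\otimes\xi)$ is supported on the $gQg^{-1}$ with $g\in\operatorname{supp}h$ and $Q\in\operatorname{supp}\xi$.*

*(ii) If $H=L_Q$, and $\xi$ is concentrated at $Q$ with value $\varphi$, then $t(h\otimes\xi)$ is the class of $h\otimes\varphi$ in $\operatorname{ind}_Q^G\mathcal H(L_Q)$.*

*(iii) The map $t$ induces an isomorphism $H_*(H,\mathcal C^H)\simeq1_\Omega H_*(G,\mathcal C)$.*

*Proof.* An element of $\operatorname{ind}_H^G\mathcal H(\omega)$ is a function $\Phi$ on $G\times_H\omega$. In degree $0$ we put
$$t\Phi(gxg^{-1})=|D_H^G(x)|^{-1/2}\,\Phi(g,x).$$
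This is an isomorphism onto $\mathcal H(\Omega)$.

The space of pairs $(y,P)$ with $y\in\Omega\cap P$ is induced from the $H$-space of pairs $(x,Q)$ with $x\in\omega\cap Q$. Hence $\Omega\cap L_I$ is the disjoint union, over $Q\in\mathcal P_I^H/H$, of the domains $L_Q\times_{H\cap L_Q}(\omega\cap L_Q)$. Applying the preceding formula in each $L_Q$, we obtain
$$1_\Omega\mathcal C_I\simeq\bigoplus_Q\operatorname{ind}_{(H\cap L_Q)U_Q}^G\mathcal H(\omega\cap L_Q).$$
On the summand indexed by $Q$, we define $t$ to be the projection given by the inclusion $H\cap Q\subset(H\cap L_Q)U_Q$. Then (i) and (ii) are clear. By Shapiro's lemma, the source and the target of this projection both have homology $H_*(H\cap L_Q,\mathcal H(\omega\cap L_Q))$. This gives (iii), once we know that $t$ commutes with the differentials.

Let $Q=LU$ and $x\in\omega\cap L$. Conjugation identifies $U\times_{H\cap U}x(H\cap U)$ with $xU$, and the Jacobian is $j(x)=|\det(1-\operatorname{Ad}x^{-1}\mid\mathfrak u/\mathfrak u\cap\mathfrak h)|$. Moreover
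$$|D^G_H(x)|^{1/2}=|D^L_{H\cap L}(x)|^{1/2}\,\delta_Q(x)^{1/2}\,\delta_{H\cap Q}(x)^{-1/2}\,j(x).$$
Therefore
$$(g^{-1}\cdot t\Phi)^{(Q)}(x)=|D^L_{H\cap L}(x)|^{-1/2}\int_{U/H\cap U}\Phi(gv,\cdot)^{(H\cap Q)}(x)\,dv .$$
This says that $t$ commutes with $d_{\Delta,I}$. The same computation inside $L_Q$ treats $d_{I,I'}$. ∎

## 3. A lemma on parabolic subgroups

In this section and the next, we fix $\alpha\in\Delta$ and put $R=P_{\Delta\setminus\{\alpha\}}$, with Weyl group $W_R$. The combinatorics is that of Satake's compactifications [Sa].

Let $\mathcal J$ consist of the empty set and the connected subsets of $\Delta$ containing $\alpha$. For $I\subset\Delta$, let $\kappa(I)\in\mathcal J$ be the connected component of $\alpha$ in $I$, taken to be empty if $\alpha\notin I$. For $J\in\mathcal J$, let $J^+$ be the union of $J$ with the simple roots other than $\alpha$ that are orthogonal to $J$. Then
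$$\kappa(I)=J\iff J\subset I\subset J^+ .$$

**Lemma 3.1.** *Let $J,J'\in\mathcal J$ with $|J'|\le|J|$, and let $Q=P_{J^+}=LU$. Let $Q'\ne Q$ be an $R$-conjugate of $P_{J'^+}$ that contains $A_L$. Then $Q'\cap L$ is conjugate under $R\cap L$ to $P_I\cap L$, for some $I\subset J^+$ with $|\kappa(I)|<|J|$.*

*Proof.* The group $Q'\cap R$ is parabolic and contains $A_L$, so $Q'\cap R\cap L$ is parabolic in $L$. After conjugating by $R\cap L$, we may assume that it contains $P_0\cap L$. Then $Q'\cap L=P_I\cap L$ with $I\subset J^+$, and $Q'=wP_{J'^+}w^{-1}$ with $w\in W_R$.

If $J\not\subset I$, we are done. Suppose that $J\subset I$. We show that $Q'=Q$. This is clear if $J$ is empty, since both groups are then $R$.

Otherwise let $\lambda$ be the fundamental coweight of $\alpha$, which is fixed by $w$. The set $w^{-1}J$ is an indecomposable, linearly independent set of roots of $L_{J'^+}$. It contains $w^{-1}\alpha$, on which $\lambda$ does not vanish. So it lies in the irreducible component with basis $J'$. Since $|J'|\le|J|$, the element $w$ maps the span of $J'$ onto that of $J$.

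Let $\mu_J$ be the projection of $\lambda$ onto the orthogonal of $J$. As $J$ is connected, $\mu_J=\lambda-\sum_{\beta\in J}c_\beta\beta^\vee$ with all $c_\beta>0$. Thus $\mu_J$ vanishes on $J^+$ and is positive on $\Delta\setminus J^+$, which means that $Q=P(\mu_J)$. Likewise $Q'=P(w\mu_{J'})$, and $w\mu_{J'}=\mu_J$. ∎

## 4. Lifting constant terms

Let $\mathcal S_I\subset\mathcal P_I$ be the compact set of $R$-conjugates of $P_I$. Let $\mathcal D_I$ be the quotient of $\mathcal C_I$ obtained by restricting sections to $\mathcal S_I$. The maps $d_{I,I'}$ pass to these quotients. We get a complex $\mathcal D$ of $R$-modules, with $\mathcal D_\Delta=\mathcal H(G)$. It is filtered by the subcomplexes
$$\mathcal D^k_I=\{\xi\in\mathcal D_I\ ;\ d_{I,I'}\xi=0\text{ for all }I'\subset I\text{ with }|\kappa(I')|<k\}.$$

The next result is the main use of the transfer.

**Proposition 4.1.** *Let $J\in\mathcal J$, $k=|J|$ and $\xi\in\mathcal D^k_{J^+}$. There exists $f\in\mathcal H(G)$ such that, in $\mathcal D$, we have $d_{\Delta,J^+}f=\xi$ and*
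$$d_{\Delta,J'^+}f=0\quad\text{for all }J'\in\mathcal J\text{ with }J'\neq J,\ |J'|\le k.\tag{1}$$

*Proof.* Write $Q=P_{J^+}=LU$. The fibre of $\mathcal D^k_{J^+}$ at $Q$ is the space $\mathcal H(L)^k$ of functions whose constant terms vanish along the $(R\cap L)$-conjugates of the $P_I\cap L$ with $|\kappa(I)|<k$. It is stable under translation by $A_L$ and under multiplication by domains of $L$.

Let $Y$ be the space of $\xi\in\mathcal D^k_{J^+}$ such that the conclusion holds for $b\xi$, for every locally constant function $b$ on $\mathcal S_{J^+}$. It is stable under these functions, under $R$ and under $\mathfrak Z(G)$. By a partition of unity, it suffices to prove that the space $Y_Q$ of its values at $Q$ is all of $\mathcal H(L)^k$.

*First step.* Let $\varphi\in\mathcal H(L)^k$ be supported in a small domain $\omega$ of $L$. We apply §2 with $H=L$.

For $|J'|\le k$, consider the image of $\varphi$ in $\mathcal C^L_{J'^+}$. Its value at $Q'$ is the constant term of $\varphi$ along $Q'\cap L$. By Lemma 3.1, it vanishes at every $Q'\in\mathcal P^L_{J'^+}\cap\mathcal S_{J'^+}$ other than $Q$. The point $Q$ occurs only for $J'=J$, and it is isolated in $\mathcal P^L_{J^+}$. With that point removed, the support is therefore a compact set disjoint from $\mathcal S_{J'^+}$.

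These compact sets remain disjoint from the $\mathcal S_{J'^+}$ after conjugation by a small enough compact open subgroup $K$ of $G$. We take $K$ so small that $K\cap Q$ also fixes $\varphi$.

Let $h\in\mathcal H(K)$. By Proposition 2.1(i) and (ii), the function $f=t(h\otimes\varphi)$ satisfies (1), and $d_{\Delta,J^+}f$ is the restriction to $\mathcal S_{J^+}$ of the section defined by $h\otimes\varphi$. For $h=1_K$, the value of this section at $Q$ is a non-zero multiple of $\varphi$. Multiplying $h$ by a function on $G/Q$ multiplies the section by the same function. Hence $\varphi\in Y_Q$.

*Second step.* Let $\varphi\in\mathcal H(L)^k$ be arbitrary. Choose an idempotent $e\in\mathfrak Z(G)$, supported on finitely many components, with $e_L\varphi=\varphi$. Then $e_L$ is also supported on finitely many components. So there is a compact open subgroup $A^0\subset A_L$ whose translations act trivially on $e_L\mathcal H(L)$.

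For each semisimple $s\in L$ there is $a\in A^0$ with $Z_G(as)\subset L$. To see this, choose a maximal torus of $L$ containing $s$. We need that no absolute root outside $L$ takes the value $1$ at $as$, and that no element of the absolute Weyl group outside that of $L$ fixes $as$. This excludes a proper Zariski closed subset of $A_L$, and $A^0$ is Zariski dense.

Cutting by domains, we can thus write $\varphi=\sum_i\varphi_i$, where $\varphi_i\in\mathcal H(L)^k$ and some translate $a_i\varphi_i$, with $a_i\in A^0$, is supported in a small domain. By the first step $a_i\varphi_i\in Y_Q$. Hence
$$\varphi=\sum_ie_L\varphi_i=\sum_ie_L(a_i\varphi_i)\in Y_Q .\qquad∎$$

**Corollary 4.2.** *If $\Delta$ is connected, then $H^q(\mathcal D)=0$ for $q>0$.*

*Proof.* Consider the map given by the constant terms,
$$\mathcal D_I^k\longrightarrow\bigoplus_{J\in\mathcal J,\ J\subset I,\ |J|=k}\mathcal D^k_{I\cap J^+}.$$
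Its kernel is $\mathcal D_I^{k+1}$, because every $I'\subset I$ with $\kappa(I')=J$ is contained in $I\cap J^+$.

It is also surjective. Both sides are spaces of sections over $\mathcal S_I$, so this can be checked on the fibre at $P_I$. If $\alpha\notin I$, there is nothing to prove. If $\alpha\in I$, it is Proposition 4.1 for the group $L_I$.

So $\mathcal D^k/\mathcal D^{k+1}$ is the direct sum, over the $J\in\mathcal J$ with $|J|=k$, of the complexes with terms $\mathcal D^k_{I\cap J^+}$, $I\supset J$. If $J=\Delta$, this complex is concentrated in degree $0$. Otherwise there is a root $\beta\in\Delta\setminus J^+$, since $\Delta$ is connected. For $\beta\notin I$, the differential from the term $I\cup\{\beta\}$ to the term $I$ is $\pm1$. The complex is then the cone of an isomorphism. ∎

## 5. The higher cohomology of the complex

Let $G'$ be simply connected, almost $F$-simple and isotropic. We recall Casselman's theorem ([BW], Chapter X, §4). An irreducible representation of $G'$ with non-zero homology in a positive degree is one of the generalized Steinberg representations
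$$v_I=C^\infty(G'/P_I)\Big/\sum_{I'\supsetneq I}C^\infty(G'/P_{I'}),\qquad I\ne\Delta .$$
Let $w_I$ be the longest element of $W_I$. The normalized Jacquet module of $v_I$ along $P_0$ has the exponent $w_\Delta w_I(-\rho)=w_{I^*}\rho$, where $I^*=-w_\Delta I$. In particular, $v_I$ has an exponent in $W_R\,\rho$ for some maximal standard parabolic subgroup $R$.

**Proposition 5.1.** *Suppose that the derived group of $G$ is such a group $G'$. Let $q>0$, and let $N$ be a quotient of $H^q(\mathcal C)$. Then $H_n(G',N)=0$ for all $n>0$.*

*Proof.* By Lemma A.1, it suffices to show that no irreducible $G'$-subquotient of $H^q(\mathcal C)$ has an exponent $x\rho$ with $x\in W_R$, whatever the maximal subgroup $R$.

Let $\mathcal C'$ be the kernel of $\mathcal C\to\mathcal D$. By Corollary 4.2, $H^q(\mathcal C)$ is a quotient of $H^q(\mathcal C')$ as an $R$-module. By the geometric lemma [BZ], the Jacquet module of $\mathcal C'_I$ along $P_0$ has a filtration indexed by the cells $P_0wP_I$ with $w\notin W_RW_I$. Since $A_{L_I}$ acts trivially on $\mathcal H(L_I)$, the group $wA_{L_I}w^{-1}$ acts on the corresponding piece by $w\delta_{P_I}^{1/2}$.

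If $x\rho$ occurs in this piece, then $\rho-w^{-1}x\rho$ vanishes on $A_{L_I}$. This difference is the sum, with multiplicities, of the positive roots made negative by $x^{-1}w$. All of them must then be roots of $L_I$. Hence $x^{-1}w\in W_I$, which is a contradiction. ∎

*From now on $G$ is semisimple.*

**Proposition 5.2.** *The natural map $\mathcal K_G\to H_0(G,\mathcal C)$ is injective.*

*Proof.* Let $G'=\prod G'_i$ be the simply connected cover of $G$, written as a product of almost $F$-simple groups. The kernel $C$ of $G'\to G$ is finite, and the image $\bar G'$ is open and normal of finite index. So it is enough to prove injectivity for the homology of $G'$.

Embed the centre of $G'_i$ in an induced torus. The push-out is a reductive group $\tilde G_i$ with derived group $G'_i$, whose $F$-points map onto those of the adjoint group. For $\gamma\in G$, choose $(\gamma_i)\in\prod\tilde G_i$ with the same adjoint image as $\gamma$.

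Let $\mathcal C(i)$ be the complex of $\tilde G_i$, with all functions restricted to the coset $G'_i\gamma_i$. It is a direct limit of direct summands of the complex of $\tilde G_i$, cut out by domains shrinking to that coset. Its cohomology is therefore a quotient of the cohomology of that complex. By Proposition 5.1 and the hyperhomology spectral sequence,
$$H_0\big(G_i',H^0(\mathcal C(i))\big)\simeq H_0\big(G_i',\mathcal C(i)\big).$$
This is trivially true when $G'_i$ is anisotropic. By the Künneth formula, the corresponding map for $\bigotimes_i\mathcal C(i)$ and $G'$ is injective.

Finally, the map $G'(\gamma_i)\to\bar G'\gamma$ identifies $1_{\bar G'\gamma}\,\mathcal C$ with the $C$-invariants in $\bigotimes_i\mathcal C(i)$, which form a direct summand. We sum over the cosets of $\bar G'$. ∎

## 6. Classes supported on singular elements

Localizing homology at semisimple classes goes back to Blanc and Brylinski [BB]; see also [Ni]. The use of the Weil representation below is modelled on an argument of Rallis and Schiffmann [RS].

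**Proposition 6.1.** *(i) The stalk of $H_0(G,\mathcal C)$ at a strongly regular element has dimension $1$.*

*(ii) The support of a non-zero class in $H_0(G,\mathcal C)$ contains a strongly regular element.*

*Proof.* We apply §2 with $H=Z_G(s)$. For (ii), we choose $s$ in the support of the given class with $\dim H$ minimal. Write $\mathfrak h=\mathfrak z\oplus\mathfrak h'$, where $\mathfrak z$ is the centre and $\mathfrak h'$ the derived algebra.

*Case 1: $\mathfrak h'=0$.* The identity component of $H$ is a torus $T$. Put $d=\dim A_T$. The proper parabolic subgroups containing $T$ triangulate a sphere of dimension $d-1$, and $\mathcal C^H$ is the tensor product of $\mathcal H(\omega)$ with the augmented cochain complex of this sphere. Its cohomology is concentrated in degree $d$, and $H_d(T,\mathbb C)$ is a line. Hence
$$H_0(H,\mathcal C^H)\simeq(\mathcal H(\omega)\otimes\varepsilon)_{H/T}$$
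for a character $\varepsilon$ of the finite group $H/T$. Taking $H=T$ gives (i). The support of a non-zero element of this space has non-empty interior in $T$, which gives (ii) in this case.

*Case 2: $\mathfrak h'\neq0$.* We derive a contradiction. For $\omega$ small enough, the map $X\mapsto s\exp X$ identifies $\mathcal C^H$ with a direct summand of the complex $\mathcal L$ with terms
$$\mathcal L_I=\bigoplus_{Q\in\mathcal P_I^H/H}\operatorname{ind}_{H\cap Q}^H\big(\mathcal H(\mathfrak z)\otimes\mathcal H(\mathfrak m_Q)\big),\qquad\mathfrak m_Q=\mathfrak h'\cap\mathfrak l_Q .$$
Its differentials are the constant terms on the Lie algebra. Our class gives a non-zero $y\in H_0(H,\mathcal L)$. By the minimality of $\dim H$, the support of $y$ is contained in $\mathfrak z$.

The metaplectic group $\mathrm{Mp}_2(F)$ acts on $\mathcal H(\mathfrak m_Q)$ by the Weil representation of the quadratic space $(\mathfrak m_Q,B)$, and it commutes with $H\cap L_Q$. A constant term consists of restricting to the orthogonal of an isotropic subspace and integrating along that subspace. This operation intertwines the Weil representations. So $\mathrm{Mp}_2(F)$ acts smoothly on $\mathcal L$ and on $H_0(H,\mathcal L)$.

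The upper unipotent subgroup acts through multiplication by the functions $\psi(bB(X,X))$, where $X\in\mathfrak h'$, $b\in F$ and $\psi$ is an additive character. These functions are invariant and equal to $1$ near the nilpotent cone, so they fix $y$. The stabilizer of $y$ is open, so it also contains a non-trivial lower unipotent element. It therefore maps onto $\mathrm{SL}_2(F)$.

Fix $a=c^2$ with $|c|\neq1$. It follows that $y$ is an eigenvector, with an eigenvalue of modulus $1$, of the operator
$$D_a\varphi(X)=|a|^{\dim\mathfrak m_Q/2}\,\varphi(aX),\qquad X\in\mathfrak m_Q .$$

Let $\mathcal L^{\rm nil}$ be obtained from $\mathcal L$ by restricting to the nilpotent cone of each $\mathfrak m_Q$. It is the direct limit of the summands of $\mathcal L$ cut out by shrinking domains around $0$ in $\mathfrak h'$. All these domains fix $y$, so $y$ has a non-zero image in $H_0(H,\mathcal L^{\rm nil})$.

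This last space has a finite $D_a$-stable filtration whose graded pieces are subquotients of the spaces
$$H_i\big(S,\mathcal H(\mathfrak z)\otimes\mathcal H(\mathcal O)\big)\simeq H_i\big(S_X,\mathcal H(\mathfrak z)\big).$$
Here $S=H\cap L_Q$, and $\mathcal O=S/S_X$ is the orbit of a nilpotent element $X\in\mathfrak m_Q$.

Let $\lambda$ be a Jacobson–Morozov cocharacter for $X$. Dilation by $a$ on $\mathcal O$ is right translation by $\lambda(c)$, and it multiplies the invariant measure by $|a|^{\dim\mathcal O/2}$. The element $\lambda(c)$ centralizes $\mathfrak z$ and a reductive complement to the unipotent radical of $S_X$. So it acts trivially on $H_i(S_X,\mathcal H(\mathfrak z))$. Consequently $D_a$ acts on the above space by
$$|a|^{(\dim\mathfrak m_Q-\dim\mathcal O)/2}.$$
Since $\mathfrak m_Q$ is reductive of the same positive rank as $\mathfrak h'$, we have $\dim\mathcal O<\dim\mathfrak m_Q$. Thus no eigenvalue has modulus $1$, which is a contradiction. ∎

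## 7. Weighted orbital integrals of weightless functions

Let $\gamma$ be strongly regular, with centralizer $T$. Put
$$WO_\gamma(f)=(-1)^{\dim A_T}\int_{G/A_T}f(g\gamma g^{-1})\,v_T(g)\,dg,$$
where $v_T$ is Arthur's weight for the Levi subgroup $Z_G(A_T)$. We use the following form of the geometric side of the local trace formula.

**Theorem 7.1** ([Ar2]; [BP1], §§5.2 and 5.5; see also [BeKa]). *The restriction of $WO_\gamma$ to $\mathcal K$ is $G$-invariant. For $f\in\mathcal K$, the function $\theta_f(\gamma)=WO_{\gamma^{-1}}(f)$ is locally constant on the strongly regular set and locally integrable on $G$. For $f'\in\mathcal H(G)$,*
$$\int_G\theta_f(\gamma)f'(\gamma)\,d\gamma=\int_G\big((g\cdot f)*f'\big)(1)\,dg .$$

In particular $\theta_{zf}(f')=\theta_f(zf')$ for $z\in\mathfrak Z(G)$. Clearly $\theta_{1_\Omega f}=1_{\Omega^{-1}}\theta_f$ for every domain $\Omega$.

**Lemma 7.2.** *For each strongly regular $\gamma$, there is $f_\gamma\in\mathcal K$ with $WO_\gamma(f_\gamma)\ne0$.*

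*Proof.* The group $G$ has an irreducible cuspidal representation $\sigma$ [BP2]. A suitable matrix coefficient $f_0$ is weightless and satisfies $\theta_{f_0}=\Theta_\sigma$ [Ar1]. The constant term of the local character expansion of $\sigma$ is non-zero [HC]. By the homogeneity of the other terms, there is a strongly regular $\gamma_0\in T$ near $1$ with $WO_{\gamma_0}(f_0)\ne0$.

Take a small domain $\omega\ni\gamma$ in $T$. Put $f_\gamma(gxg^{-1})=f_0(g\gamma_0g^{-1})$ for $x\in\omega$, and extend by zero. By §2, the vanishing of the constant terms along a strongly regular class of $T$ depends only on the corresponding function on $G/T$. So $f_\gamma$ is weightless, and $WO_\gamma(f_\gamma)=WO_{\gamma_0}(f_0)$. ∎

We also recall the density theorems of Harish-Chandra and Kazhdan ([HC], [Ka]). For $f'\in\mathcal H(G)$, the following are equivalent: $f'$ is zero in $\mathcal H(G)_G$; its regular orbital integrals vanish; all the $\Theta_\pi(f')$ vanish.

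**Theorem 7.3.** *The map $f\mapsto\theta_f$ is an isomorphism from $\mathcal K_G$ onto the span of the distributions $1_\Omega\Theta_\pi$, where $\pi$ is irreducible and $\Omega$ is a bounded domain.*

*Proof.* Suppose that $\theta_f=0$, and let $\gamma$ be strongly regular. By Propositions 5.2 and 6.1(i), the stalk of $\mathcal K_G$ at $\gamma$ has dimension at most $1$. The form $WO_\gamma$ factors through this stalk, and it is non-zero by Lemma 7.2. So the class of $f$ has zero stalk at $\gamma$. By Proposition 6.1(ii) it vanishes in $H_0(G,\mathcal C)$, and by Proposition 5.2 it vanishes in $\mathcal K_G$.

We now determine the image. Fix a bounded domain $\Omega$ and an idempotent $e\in\mathfrak Z(G)$ supported on finitely many components. Let $E$ be the span of the $1_\Omega\Theta_\pi$ with $e\pi=\pi$.

The space $E$ has finite dimension. Indeed, the Grothendieck group of a block is spanned by finitely many families $i_P(\sigma\otimes\chi)$, with $\chi$ unramified [BDK]. On $\Omega$, the character of such a representation depends linearly on the restriction of $\chi$ to $\Omega\cap L$. This set meets only finitely many cosets of the common kernel of the unramified characters of $L$.

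We claim that
$$E=\{1_\Omega\theta_{ef}\ ;\ f\in\mathcal K\}.\tag{2}$$
As $E$ has finite dimension, it suffices to show that the two sides have the same annihilator in $\mathcal H(\Omega)$. If $f'$ is killed by $E$, then all traces of $ef'$ vanish. So $ef'$ is zero in $\mathcal H(G)_G$, and $\theta_{ef}(f')=\theta_f(ef')=0$. Conversely, suppose that $\theta_f(ef')=0$ for all $f\in\mathcal K$. Taking for $f$ the functions $f_\gamma$, cut by small domains, we see that the regular orbital integrals of $ef'$ vanish. Hence $f'$ is killed by $E$.

This proves (2). Since $1_\Omega\theta_{ef}$ is the image of $1_{\Omega^{-1}}ef\in\mathcal K$, and every element of $\mathcal K$ has this form for suitable $e$ and $\Omega$, the theorem follows. ∎

## 8. A character formula at the compact elements

The compact elements of $G$ form a bounded domain $G_c$, stable under inversion. Put $\mathcal K^c=1_{G_c}\mathcal K$, a direct summand of $\mathcal K$.

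**Theorem 8.1.** *Let $\pi$ be a representation of $G$ of finite length.*

*(i) There is a unique $f_\pi\in\mathcal K_G^c$ such that*
$$\Theta_\pi(\gamma)=WO_{\gamma^{-1}}(f_\pi)$$
*for all compact strongly regular $\gamma$. The classes $f_\pi$ span $\mathcal K^c_G$.*

*(ii) The image of $f_\pi$ in $\mathcal H(G)_G$ is the class of the Euler–Poincaré function of $\pi$. If $\pi$ is in the discrete series, every representative of $f_\pi$ is thus a pseudo-coefficient of $\pi$.*

*Proof.* Assertion (i) is Theorem 7.3, cut by $1_{G_c}$.

Since $f_\pi$ is weightless, its non-elliptic regular orbital integrals vanish. An elliptic regular element $\gamma$ is compact, and $WO_\gamma$ is then the ordinary orbital integral, whose value is $\Theta_\pi(\gamma^{-1})$. The Euler–Poincaré function has the same orbital integrals ([SS], §III.4). We conclude by density. ∎

**Remark 8.2.** The proof of (2) shows that $f_\pi$ is a linear combination of functions $1_{G_c}\,ef_\gamma$, where $e$ is the idempotent of the blocks met by $\pi$. So the weightless pseudo-coefficients of all representations are obtained by transfer from a single cuspidal matrix coefficient.

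## 9. The compactified Chern character

We first state our conventions for the objects in the conjecture of [BeKa]. We work with one Bernstein block $\mathfrak s$ at a time. Its finitely generated objects are the finitely generated modules over an algebra $\mathcal A$, which is finite over its centre $\mathcal O(Z)$.

– A *compactification* is a projective variety $\bar Z$ containing $Z$ as an open subset, with a coherent sheaf of algebras $\bar{\mathcal A}$ extending $\mathcal A$. We write $\overline{Sm}$ for the category of coherent $\bar{\mathcal A}$-modules.

– $HH_0(\overline{Sm})$ is the Hochschild homology of this abelian category, that is, of its bounded derived category [Ke]. A representation $\pi$ of finite length is an object of $\overline{Sm}$, so it has a Chern character $\overline{ch}(\pi)$ there.

– $HH_0^c=\varprojlim_nH^0(\bar Z,\mathcal I^n\otimes^L\mathcal G)$ is Hochschild homology with compact support. Here $\mathcal I$ is the ideal of $\bar Z\setminus Z$, and $\mathcal G$ is the Hochschild complex of the sheaf $\bar{\mathcal A}$. It maps to $HH_0(\overline{Sm})$ through $H^0(\bar Z,\mathcal G)$.

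**Hypothesis 9.1.** *For each compact open subgroup $K$ and each irreducible representation $\tau$ of $K$, the form $\pi\mapsto\dim\operatorname{Hom}_K(\tau,\pi)$ on the block is a linear combination of forms $\pi\mapsto\sum_i(-1)^i\dim\operatorname{Ext}^i(\bar M,\pi)$, where $\bar M$ is a perfect complex of $\bar{\mathcal A}$-modules.*

This holds if the $\mathfrak s$-components of the projective modules $\operatorname{ind}_K^G\tau$ extend to perfect complexes, for instance if $\bar{\mathcal A}$ has finite global dimension.

It can always be arranged. By the finiteness of $E$ in §7, finitely many of these projective modules $M_1,\dots,M_n$ suffice. Choose coherent extensions $\bar M_j$, and replace $\bar{\mathcal A}$ by $\mathcal End(\bar{\mathcal A}\oplus\bar M_1\oplus\dots\oplus\bar M_n)^{\rm op}$. The category is unchanged over $Z$, and each $M_j$ now extends to a direct summand of the sheaf of algebras.

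Let $\mathcal K^c_{G,\mathfrak s}$ be the span of the $f_\pi$ with $\pi$ in the block.

**Theorem 9.2.** *We have $\mathcal K_G^c=\bigoplus_{\mathfrak s}\mathcal K^c_{G,\mathfrak s}$. For every compactification of the block $\mathfrak s$, there is a unique linear map*
$$\mathcal K^c_{G,\mathfrak s}\longrightarrow\operatorname{Im}\big(HH_0^c\to HH_0(\overline{Sm})\big)$$
*sending $f_\pi$ to $\overline{ch}(\pi)$, and it is surjective. Under Hypothesis 9.1 it is an isomorphism. Through this isomorphism,*
$$\Theta_\pi(\gamma)=WO_{\gamma^{-1}}\big(\overline{ch}(\pi)\big)$$
*for all compact strongly regular $\gamma$.*

*Proof.* In the complexified Grothendieck group, the elements whose character vanishes on $G_c$ are the linear combinations of the differences $i_P(\sigma\otimes\chi)-i_P(\sigma)$, with $\chi$ unramified. This is the duality between the rigid cocentre and the rigid quotient ([Da], [CH]). By Theorem 8.1, these differences generate all the relations among the $f_\pi$. Each of them lies in a single block, whence the direct sum.

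By Lemma B.1, the same relations hold among the $\overline{ch}(\pi)$, and these classes span the image of $HH_0^c$. So the map exists and is surjective.

If $\bar M$ is perfect, then $R\operatorname{Hom}(\bar M,\cdot)$ takes bounded coherent complexes to finite-dimensional complexes, because $\bar Z$ is projective. It induces a linear form on $HH_0(\overline{Sm})$, whose value at $\overline{ch}(\pi)$ is $\sum_i(-1)^i\dim\operatorname{Ext}^i(\bar M,\pi)$.

Under Hypothesis 9.1, a combination of representations with zero Chern character therefore has zero restriction to every compact open subgroup. Its character vanishes on $G_c$. By the uniqueness in Theorem 8.1, the corresponding combination of the $f_\pi$ is zero. ∎

## Appendix A. Homology and irreducible subquotients

**Lemma A.1.** *Let $N$ be a smooth representation of a semisimple $p$-adic group $G$. If $H_n(G,V)=0$ for every irreducible subquotient $V$ of $N$, then $H_n(G,N)=0$.*

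*Proof.* Homology commutes with direct limits, so we may suppose that $N$ is finitely generated, hence noetherian. If the lemma fails, we may pass to a quotient and assume that $H_n(G,N)\ne0$, while $H_n$ vanishes on all proper quotients of $N$. Then $H_n$ is non-zero on every non-zero submodule of $N$.

Let $\mathfrak m\subset\mathfrak Z(G)$ be the annihilator of the trivial representation. It kills $H_n(G,N)$. If some $z\in\mathfrak m$ acted injectively on $N$, then $H_n(G,N)$ would embed in $H_n(G,N/zN)=0$. So $\mathfrak m$ consists of zero divisors on $N$.

Since $N$ is admissible over a noetherian quotient of $\mathfrak Z(G)$, the ideal $\mathfrak m$ is an associated prime. Thus $N$ has a non-zero submodule killed by $\mathfrak m$. This submodule has finite length, so it contains an irreducible one. That is a contradiction. ∎

## Appendix B. Hochschild homology with compact support

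We keep the notation of §9.

**Lemma B.1.** *The class $\overline{ch}(i_P(\sigma\otimes\chi))$ does not depend on the unramified character $\chi$. The image of $HH_0^c$ in $HH_0(\overline{Sm})$ is spanned by the classes $\overline{ch}(\pi)$.*

*Proof.* (a) Let $\sigma$ be irreducible, and let $X$ be the torus of unramified characters of $L$, of dimension $d$. The family $i_P(\sigma\otimes\chi)$ is a module $M$ over $\mathcal A\otimes_{\mathcal O(Z)}\mathcal O(X)$, where $X\to Z$ is finite. Choose a smooth projective $\bar X\supset X$ to which this morphism extends, and a coherent extension $\bar M$ of $M$.

Tensoring with $\bar M$ and pushing forward defines a functor from perfect complexes on $\bar X$ to the derived category of $\overline{Sm}$. It takes the point $\chi$ to $i_P(\sigma\otimes\chi)$. All points have the same class in $HH_0(\bar X)=\bigoplus_iH^i(\bar X,\Omega^i)$, which proves the first assertion.

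The complexes supported at $\chi$ have $HH_0$ equal to $H^d_\chi(\Omega^d)$. This space maps into the line $H^d(\bar X,\Omega^d)$, which is spanned by the class of a point. So its image in $HH_0(\overline{Sm})$ is spanned by $\overline{ch}(i_P\sigma)$.

(b) The space $H^0(\bar Z,\mathcal G)$ has finite dimension, and its dual is $H^0(\bar Z,\mathbb D\mathcal G)$, where $\mathbb D$ is Serre–Grothendieck duality. An element of this dual kills $HH^c_0$ if and only if it restricts to zero on $Z$. It kills the local cohomology $H_z^0(\mathcal G)$ at a closed point $z\in Z$ if and only if it vanishes in the completed stalk at $z$.

Since $Z$ is affine, the image of $HH_0^c$ is therefore the sum of the images of the $H^0_z(\mathcal G)$. By localization, $H^0_z(\mathcal G)$ is $HH_0$ of the category of perfect complexes of $\mathcal A$-modules supported at $z$. These include the modules of finite length at $z$, because $\mathcal A$ has finite global dimension.

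(c) Let $\mathfrak m$ be the ideal of $z$, and put $\mathcal A_z^\vee=\varinjlim(\mathcal A/\mathfrak m^n\mathcal A)^*$. The character pairing defines a map from $H^0_z(\mathcal G)$ to the traces in $\mathcal A_z^\vee$. We claim that it is injective.

Let $\Phi$ be the forgetful functor on complexes with $\mathfrak m$-torsion cohomology, and $\Phi^R=\mathcal A^\vee_z\otimes(\cdot)$ its right adjoint. In terms of categorical traces, our map is the one induced by the unit,
$$\operatorname{Tr}(\mathrm{Id})\longrightarrow\operatorname{Tr}(\Phi^R\Phi)=\operatorname{Tr}(\Phi\Phi^R)=\mathcal A_z^\vee .$$

The algebra $\mathcal A\otimes\mathcal A^{\rm op}$ describes a block of $G\times G$, so it is noetherian of finite global dimension. Hence $\mathcal A$ has a finite resolution $B_\bullet$ by finitely generated projective bimodules, with $B_0=\mathcal A\otimes\mathcal A$. The functors $R\Gamma_z\operatorname{Hom}_{\mathcal A}(B_i,\cdot)$ form a finite right resolution of the identity, which begins with the unit. Each is a summand of a finite sum of copies of $\Phi^R\Phi$, so its trace is concentrated in degree $0$.

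Thus $\operatorname{Tr}(\mathrm{Id})$ is computed by a complex in non-negative degrees with first term $\mathcal A_z^\vee$. This proves the claim.

(d) Choose finitely many families $(X_j,M_j)$ as in (a) that span the Grothendieck group of the block. By the density theorem, their traces embed $\mathcal A/[\mathcal A,\mathcal A]$ in $\bigoplus_j\mathcal O(X_j)$. These are finite $\mathcal O(Z)$-modules. By the Artin–Rees lemma, every trace in $\mathcal A_z^\vee$ extends to a linear form on $\bigoplus_j\mathcal O(X_j)$ with finite support above $z$.

By residues, such a form is given by elements of the spaces $H^{d_j}_\chi(\Omega^{d_j})$, where $d_j=\dim X_j$. The character pairing is compatible with the functors of (a). So (c) shows that the images of these spaces span $H_z^0(\mathcal G)$. The second assertion now follows from (a) and (b). ∎

## References

[Ar1] J. Arthur, *The characters of supercuspidal representations as weighted orbital integrals*, Proc. Indian Acad. Sci. 97 (1987).

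[Ar2] J. Arthur, *A local trace formula*, Publ. Math. IHÉS 73 (1991).

[BB] P. Blanc, J.-L. Brylinski, *Cyclic homology and the Selberg principle*, J. Funct. Anal. 109 (1992).

[BDK] J. Bernstein, P. Deligne, D. Kazhdan, *Trace Paley–Wiener theorem for reductive $p$-adic groups*, J. Analyse Math. 47 (1986).

[Be] J. Bernstein, *Le « centre » de Bernstein*, in Représentations des groupes réductifs sur un corps local, Hermann, 1984.

[BeKa] R. Bezrukavnikov, D. Kazhdan, *Character values and Hochschild homology*, arXiv:1803.09442.

[Bez] R. Bezrukavnikov, *Homological properties of representations of $p$-adic groups related to geometry of the group at infinity*, arXiv:math/0406223.

[BP1] R. Beuzart-Plessis, *A local trace formula for the Gan–Gross–Prasad conjecture for unitary groups: the Archimedean case*, Astérisque 418 (2020). The sections cited also treat $p$-adic fields.

[BP2] R. Beuzart-Plessis, *A short proof of the existence of supercuspidal representations for all connected reductive $p$-adic groups*, Pacific J. Math. 282 (2016).

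[Br] P. Broussous, *Transfert du pseudo-coefficient de Kottwitz et formules de caractère pour la série discrète de $\mathrm{GL}(N)$ d'un corps local*, arXiv preprint, March 2012.

[BS] P. Broussous, P. Schneider, *Simple characters and coefficient systems on the building*, arXiv:1402.2501.

[BW] A. Borel, N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS, 2000.

[BZ] J. Bernstein, A. Zelevinsky, *Induced representations of reductive $p$-adic groups I*, Ann. Sci. ÉNS 10 (1977).

[CH] D. Ciubotaru, X. He, *Cocenters of $p$-adic groups, III: Elliptic and rigid cocenters*, Peking Math. J. 4 (2021).

[Da] J.-F. Dat, *On the $K_0$ of a $p$-adic group*, Invent. Math. 140 (2000).

[HC] Harish-Chandra, *Admissible invariant distributions on reductive $p$-adic groups*, University Lecture Series 16, AMS, 1999.

[Ka] D. Kazhdan, *Cuspidal geometry of $p$-adic groups*, J. Analyse Math. 47 (1986).

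[Ke] B. Keller, *On the cyclic homology of exact categories*, J. Pure Appl. Algebra 136 (1999).

[Ko] R. Kottwitz, *Tamagawa numbers*, Ann. of Math. 127 (1988).

[Ni] V. Nistor, *Higher orbital integrals, Shalika germs, and the Hochschild homology of Hecke algebras*, arXiv:math/0008133.

[RS] S. Rallis, G. Schiffmann, *Multiplicity one conjectures*, arXiv:0705.2168.

[Sa] I. Satake, *On representations and compactifications of symmetric Riemannian spaces*, Ann. of Math. 71 (1960).

[SS] P. Schneider, U. Stuhler, *Representation theory and sheaves on the Bruhat–Tits building*, Publ. Math. IHÉS 85 (1997).

[Wa] J.-L. Waldspurger, *Une formule intégrale reliée à la conjecture locale de Gross–Prasad*, Compos. Math. 146 (2010).
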